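\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\proj}{\mathbf P}
\newcommand{\bN}{\mathbf N}
\newcommand{\bE}{\mathbf E}
\newcommand{\nS}{\mathrm S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsu}{\mathfrak{su}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
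\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\oZ}{\overline Z}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\pure}{\mathrm p}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Linearity of bi-algebraic subvarieties]{Bi-algebraic subvarieties of strata: linearity in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Klingler and Lerer showed that a bi-algebraic curve in a stratum of abelian differentials is linear when the differential does not lie in the constant part of the cohomology. We prove this for bi-algebraic subvarieties of every dimension, and determine their monodromy. By examples of Deroin and Matheus, the hypothesis cannot be removed in general. We show that it can be removed in genus at most three.
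\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Strata and their bi-algebraic subvarieties}
Let $\alpha$ be a partition of $2g-2$. The stratum $\nS_\alpha$ classifies pairs $(C,[\omega])$, where $C$ is a smooth projective curve of genus $g$ with a level structure of fixed level at least $3$, and $\omega$ is a holomorphic one-form with zeroes of type $\alpha$, taken up to scaling. The class of $\omega$ in the cohomology of $C$ relative to these zeroes provides local coordinates on $\nS_\alpha$ \cite{Ve}.

Following Klingler and Lerer \cite{KL}, an irreducible closed algebraic subvariety $W\subset\nS_\alpha$ is \emph{bi-algebraic} if it is also algebraic in these period coordinates. It is \emph{linear} if it is given there by linear equations. The best known linear subvarieties come from $\mathrm{GL}^+(2,\RR)$-orbit closures. Others, not defined by real equations, come from cyclic covers of $\proj^1$.

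\subsection{The linearity problem}
Klingler and Lerer conjectured that all bi-algebraic subvarieties are linear \cite[Conjecture 2.7]{KL}. They proved it inside isoperiodic leaves, for curves in genus two, and for \emph{curves} satisfying the following condition \cite[Theorem 2.8]{KL}.

\begin{defi}
The subvariety $W$ satisfies condition $(\star)$ if, over the smooth locus of $W$, the class of $\omega$ does not always lie in the largest constant local subsystem of $H^1(C,\CC)$.
\end{defi}

Because of the level structure, $(\star)$ says that the absolute class of a general $\omega$ has an infinite monodromy orbit. Deroin and Matheus \cite{DM} then disproved the conjecture, with non-linear curves in genus $7$ and $10$ and surfaces in genus $10$. Their examples violate $(\star)$. In related work, Bakker and Tsimerman \cite{BT} proved the Ax--Lindemann conjecture of \cite{KL}, and Benirschke \cite{Be} described the bi-algebraic subvarieties of meromorphic strata of genus zero.

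This leaves the question whether $(\star)$ implies linearity in dimension greater than one. The proof for curves is representation-theoretic: among the orbits allowed by Satake's classification, the one-dimensional ones are lines. In higher dimension the same classification allows quadrics, Grassmannians, Segre varieties and many cones, so one has to use the geometry of the underlying curves.

\section{Results}

\subsection{Subvarieties with infinite monodromy}
Our main result removes the restriction on the dimension.

\begin{theor}\label{main}
Let $W\subset\nS_\alpha$ be a bi-algebraic subvariety, of any dimension, satisfying $(\star)$. Then $W$ is linear. Moreover the absolute periods of $\omega$ span an irreducible local system $M$, on which the connected algebraic monodromy group acts as $\mathrm{SL}(M)$ or $\mathrm{Sp}(M)$.
\end{theor}

For $\mathrm{GL}^+(2,\RR)$-invariant subvarieties the second assertion is due to Wright \cite{Wr} and Filip \cite{Fi}, who use dynamics. Here it holds for all linear subvarieties satisfying $(\star)$, whether or not their equations are real.

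The proof is an induction on the dimension. A counterexample carries vector fields, or holomorphic one-forms, which are not multiples of $\omega$. The positivity of $\overline{\mathcal M}_{g,n}$ forces them to have poles on the boundary, as in Arakelov's rigidity theorem. A suitable Chern class selects a pole along which the monodromy stays large, and the induction hypothesis then shows that this pole cannot exist.

The Chern class generalizes Faber's class $\lambda_g\lambda_{g-1}$ \cite{Fa}. We control its vanishing with the Ax--Schanuel theorem, in the way Andr\'e, Corvaja and Zannier \cite{ACZ} control the rank of Betti maps. We also use Satake's classification, as in \cite{KL}; the twisted differentials of \cite{BCGGM}; and a variant of the negativity lemma of birational geometry. Passing to the top level of a degeneration is a familiar device for linear subvarieties \cite{CW,BDG}. The comparison of the tautological bundle with $\psi$-classes is borrowed from Chen \cite{Ch}.

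\subsection{Small genus}
In genus at most three we can also treat the subvarieties violating $(\star)$.

\begin{theor}\label{small}
If $g\le3$, every bi-algebraic subvariety of $\nS_\alpha$ is linear.
\end{theor}

\begin{rem}
By \cite{DM}, the smallest genus containing a non-linear bi-algebraic subvariety thus lies between $4$ and $7$. We do not determine it, and we do not classify the subvarieties violating $(\star)$ in higher genus.
\end{rem}

\subsection{Organization of the paper}
Section \ref{prelim} collects facts on monodromy, positivity and degenerations. Section \ref{large} constructs boundary divisors with large monodromy, and Section \ref{poles} studies poles along them. Theorem \ref{main} is proved in Section \ref{proof}, and Theorem \ref{small} in Section \ref{genus}.

\section{Preliminaries}\label{prelim}

\subsection{Families and their monodromy}
The induction requires marked points which are not zeroes and, at one place, poles. A \emph{family} is a smooth irreducible variety $Z$ with a generically finite map to a stratum of triples $(C,(x_i),[\omega])$, where $(C,x_1,\dots,x_n)$ is a smooth stable pointed curve and $\operatorname{div}\omega=\sum m_ix_i$. We assume $m_i\ge0$ unless the family is called meromorphic. Let $\widehat Z\to Z$ be the $\CC^*$-bundle of choices of $\omega$. Put
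\[V=H^1(C,\{x_i\};\CC),\qquad H=H^1(C,\CC),\qquad W_0=\ker(V\to H).\]
In the meromorphic case the poles are removed from $C$ in the definition of $V$. In all cases the class of $\omega$ in $V$ gives local coordinates on the unprojectivized stratum \cite{Ve,BCGGM2}.

Let $Y\subset V$ be the Zariski closure of the periods on the universal cover of $\widehat Z$. The family is \emph{bi-algebraic} if $\dim Y=\dim\widehat Z$. Let $Y^\pure\subset H$ be the closure of the projection of $Y$, and $M$ its linear span. We freely replace $Z$ by an open subset or a generically finite cover.

Let $\fg^\rel$ and $\fg$ be the complex Lie algebras of the algebraic monodromy groups of $V$ and $H$. The algebra $\fg$ is semisimple, and $\fg^\rel=\fg\ltimes\fu$ with $\fu\subset\Hom(H,W_0)$. The variety $Y$ is invariant under $\fg^\rel$. The choice of a Levi subalgebra identifies $\fg H$ with $\fg V\subset V$. Condition $(\star)$ reads $\fg M\neq0$.

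\begin{lem}\label{levi}
\begin{enumerate}
\item Let $X\in\fg$, and suppose that $X\omega\in H$ is the class of a holomorphic form $\xi$. Then the class of $\xi$ in $V$ lies in $X\omega+[X,\fu]\omega$. In particular it is tangent to $Y$.
\item If $M\subset\fg H$, then $Y$ is the closure of the union of the $y+\fu y$, for $y\in Y^\pure$.
\end{enumerate}
\end{lem}

\begin{proof}
At a given point, $V=I\oplus W_0$, where $I$ consists of the classes of harmonic forms. As $\fg^\rel$ is a mixed Hodge substructure of $\End V$ \cite{An}, its elements preserving $I$ form a Levi subalgebra $\mathfrak l$. So $\mathfrak l=(1+n)\fg(1-n)$ for some $n\in\fu$. The class of $\xi$ is then $(X+[n,X])\omega$. In (2) we have $\omega\in\mathfrak lV=(1+n)\fg V$.
\end{proof}

Suppose that $Y^\pure=M$ is a non-trivial irreducible module. Then $\fu$ restricts to $\Hom(M,R)$ for some $R\subset W_0$, and $Y=M\oplus R$ by Lemma \ref{levi}(2). So Theorem \ref{main} follows from the next statement.

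\begin{theor}\label{tech}
Let $Z$ be a bi-algebraic family with $\fg M\ne0$. Then $Y^\pure=M$, and $\fg$ acts on $M$ as $\fsl(M)$ or $\fsp(M)$.
\end{theor}

A simple factor of $\fg$ is called compact or non-compact according to its real form. The Higgs field of $H$ takes values in the $(-1,1)$-part of the non-compact factors. We use the following classical facts \cite{Sa,De}.

\begin{theor}[Satake]\label{satake}
Every simple factor of $\fg$ has a non-compact conjugate under $\operatorname{Aut}(\CC)$. At most one non-compact factor acts non-trivially on a given irreducible submodule of $H$. The possible non-compact factors, with their non-trivial irreducible representations occurring in $H$, are:
\begin{enumerate}
\item[(A)] $\fsu(n,1)$ with the $\bigwedge^k\CC^{n+1}$, and $\fso(n,2)$, $n\ge5$, with the spin or half-spin representations;
\item[(B)] $\fsu(p,q)$ with $p,q\ge2$, $\fsp(2n,\RR)$ with $n\ge2$, and $\fso^*(2n)$ with $n\ge5$, each with its standard representation and the dual one.
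\end{enumerate}
\end{theor}

If $N$ is such a representation, the corresponding isotypic part of $H$ is $N\otimes U$, where $U$ is unitary and of a single Hodge type. After a base change the monodromy lifts to the simply connected group with Lie algebra $\fg$: the obstruction is a class in $H^2$ with finite coefficients, and it dies on a generically finite cover. We may therefore regard all $\fg$-modules as local systems.

\begin{theor}[Ax--Schanuel, {\cite{BCFN}, \cite[Theorem 1.3]{BT}}]\label{AS}
Let $Z'$ be a smooth variety carrying a polarized variation of $\ZZ$-Hodge structures with connected algebraic monodromy group $G'$. Let $\mathcal P\to Z'$ be the associated flat algebraic $G'$-torsor. Let $\cU$ be an irreducible analytic germ in a leaf of $\mathcal P$, with Zariski dense image in $Z'$. Then the Zariski closure of $\cU$ has dimension at least $\dim\cU+\dim G'$.
\end{theor}

\subsection{Positivity}
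We choose a smooth projective $\oZ\supset Z$, with normal crossing boundary $\Delta$, over which the curves extend to a stable family $\pi:\cC\to\oZ$. Let $K_\pi$ be its relative dualizing sheaf. We arrange that all local monodromies are unipotent, and that $\CC\omega$ extends to a line subbundle $L$ of $\pi_*K_\pi$. Variations of Hodge structures are extended canonically to $\oZ$. The map $Z\to\mathcal M_{g,n}$ is generically finite, which gives the first two of the following facts.

\begin{enumerate}
\item[(P1)] The cotangent classes $\psi_i$ are nef and big on $\oZ$, and $K_\pi(\sum x_i)$ is big on $\cC$ \cite[\S4]{Ke}.
\item[(P2)] Let $\cQ=\pi_*K_\pi^{2}(\sum x_i)$ be the pull-back of the logarithmic cotangent bundle of $\overline{\mathcal M}_{g,n}$. Then $\cQ$ is nef, and a line bundle receiving a non-zero map from $\bigwedge^r\cQ$, $r\ge1$, is big.
\item[(P3)] Hodge bundles of weight one are nef. Their Chern numbers, including products with smooth classes, are computed by the Chern forms of the Hodge metric \cite[\S5]{Ko1}.
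\end{enumerate}
Without marked points, (P2) is due to Koll\'ar \cite{Ko2} and Viehweg \cite{Vi}. The general case follows after base change, by taking an admissible Galois cover $\cC'\to\cC$ branched at every $x_i$: the bundle $\cQ$ is the invariant part of $\pi'_*K_{\pi'}^2$.

We also recall that a line bundle receiving a non-zero map from a nef bundle is pseudo-effective. It has non-negative degree on every curve along which the map is non-zero.

\subsection{Boundary divisors}
Let $D$ be a component of $\Delta$, and $\widehat D$ its preimage in the complement of the zero section of $L$. We work near a general point of $D$, with local equation $t$. Let $T$ be the logarithm of the local monodromy on $H$, and let the $C_a$ be the normalized components of the fibre, labelled over a finite cover of $D$.

Along $C_a$ we write $\omega=t^{\ell_a}(\omega_a+O(t))$ with $\omega_a\neq0$, and call $\ell_a\geq 0$ the \emph{level} of $C_a$. The components of level $0$ are the \emph{top} components, and the others are the \emph{lower} ones. With its marked points and nodes, $(C_a,[\omega_a])$ defines a possibly meromorphic family $Z_a$, the image of $D$ in a stratum. We write $V_a$ for its relative cohomology. Note that $\dim Z_a<\dim Z$.

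Near a node $xy=t^m$ joining $C_a=\{y=0\}$ to $C_b$, with $\ell_a\le\ell_b$, the form $\omega$ vanishes at most along the fibre. Hence
\begin{equation}\label{node}
\omega=(\text{unit})\cdot t^{\ell_a}x^\kappa\,\frac{dx}{x},\qquad \kappa\ge0,\qquad \ell_b=\ell_a+\kappa m .
\end{equation}
The periods of a holomorphic section of $\pi_*K_\pi$ lie in $\cO[\log t]$. By the Picard--Lefschetz formula, $T\omega=0$ if and only if $\omega$ vanishes on all vanishing cycles. In that case $\kappa>0$ at every node, and the top differentials are holomorphic.

\begin{lem}\label{lead}
For every relative cycle $\sigma$ of $(C_a,\omega_a)$, some period of $\omega$ lies in
\[t^{\ell_a}\Bigl(\int_\sigma\omega_a+t\,\cO[\log t]\Bigr).\]
The periods of $\omega_a$ are not all zero. Both statements also hold for meromorphic families.
\end{lem}

\begin{proof}
By stability, each component has a marked point or a node which is not a pole. So an end of $\sigma$ lying at a node can be continued, through components of increasing level, to a marked point. Now integrate using \eqref{node}. The periods of $\omega_a$ are not all zero because they are local coordinates and detect its scaling.
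\end{proof}

We call $D$ \emph{vertical} if it has a lower component. We call it \emph{tight} if the map sending a point of $\widehat D$ to the collection of its top differentials is generically finite.

\begin{lem}\label{tight}
Let $Z$ be bi-algebraic, and let $D$ be vertical and tight with $T\omega=0$. Then the periods of $\omega$ extend holomorphically to $\widehat D$. Their values there are Zariski dense in a divisor $Y_D\subset Y$, and fill an open subset of it. Every $Z_a$ is bi-algebraic.
\end{lem}

\begin{proof}
The periods are single valued near $\widehat D$, so they extend. Their limits include the periods of the top differentials, among which we can choose local coordinates on $\widehat D$. Since $D$ is vertical, the order along $D$ is a non-trivial valuation of the function field of $Y$. Its residue field thus has transcendence degree at most $\dim Y-1=\dim\widehat D$. This field contains the limits of all periods and, by Lemma \ref{lead}, the ratios of the periods of each $\omega_a$. So all of these are algebraic functions of the chosen coordinates.
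\end{proof}

The monodromy of a punctured tubular neighbourhood of the general part of $D$ defines a subalgebra $\fg_D\subset\fg^\rel$, which preserves $Y_D$. A Levi $\QQ$-subalgebra of $\fg_D$ is isomorphic to the monodromy algebra of $\bigoplus_aH^1(C_a)$, because the other graded pieces of the limit of $V$ have finite monodromy. When studying $D$, we choose the Levi subalgebra of $\fg^\rel$ so that it contains this one.

\section{Boundary divisors with large monodromy}\label{large}

\subsection{The setting}
Let $Z$ be a bi-algebraic family with $\fg M\neq0$. We choose a simple factor $\fg_1$ with $\fg_1M\ne0$, \emph{non-compact if possible}, and denote by $G_1$ the corresponding group. Put $H_\bullet=\fg_1H$ and $M_\bullet=\fg_1M$. We write the absolute class of $\omega$ as
\[\omega=\omega_\circ+\omega_\bullet,\qquad \fg_1\omega_\circ=0,\quad\omega_\bullet\in M_\bullet .\]
Both terms are classes of holomorphic forms. If $\fg_1$ is compact, no non-compact factor acts on $M$, so $M$ is a unitary local system contained in $H^{1,0}$.

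Choose $\sigma\in\operatorname{Aut}(\CC)$ such that $\fg_1'=\sigma(\fg_1)$ is non-compact, with $\sigma=\mathrm{id}$ if $\fg_1$ is already non-compact. Let $N$ be an irreducible $\fg_1$-module occurring in $M_\bullet$, and put $N'=\sigma(N)$. Let $E=(N')^{1,0}$, $E^\dagger=(N'/E)^*$ and $\lambda=c_1(E)=c_1(E^\dagger)$. Let $\varphi$ be the period map of $N'$, with values in the Hermitian symmetric domain $\DD$ of $\fg_1'$.

If $\fg_1'=\fso(6,2)$ and only one half-spin representation occurs in $M_\bullet$, we use triality to view it as $\fso^*(8)$, of type (B). We say that we are in the \emph{mixed case} if $\fg_1'=\fsu(p,q)$ is of type (B) and both $N$ and $N^*$ occur in $M_\bullet$. Define
\[
\bN=\begin{cases}(N')^{\oplus\dim N'}&\text{in type (A)},\\ N'\oplus N'\oplus N'^*&\text{in the mixed case},\\ N'\oplus N'^*&\text{in the other cases of type (B)}.\end{cases}
\]
Let $\bE=\bN^{1,0}$. Let $e$ be the rank of the map $X\mapsto Xx$ on $(\fg_1')^{-1,1}$, for general $x\in\bE$. In type (A), $e=\dim\DD=n$. In the mixed case, $e\le2(p+q)-4$. Otherwise $e$ equals $p+q-1$, $2n-1$ and $2n-3$ for $\fsu(p,q)$, $\fsp(2n,\RR)$ and $\fso^*(2n)$ respectively.

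\begin{lem}\label{orbit}
The orbit $G_1[\omega]\subset\proj M$ has dimension at least $e$. If equality holds, then $\omega=v\otimes u\in N\otimes U$, and $\fg_1$ acts on $N$ as $\fsl(N)$ or $\fsp(N)$. In particular $\dim Z>e$ if $Z$ contradicts Theorem \ref{tech}.
\end{lem}

\begin{proof}
In the mixed case the orbit has dimension at least $2(p+q)-2$. In the other cases, consider the closed orbit in $\proj N$. It has dimension $k(n+1-k)$ for $\bigwedge^k\CC^{n+1}$, and $m(m-1)/2$ for the spin representations of $\fso_{2m-1}$ and $\fso_{2m}$. In type (B) its dimension is $p+q-1$, $2n-1$ or $2n-2$. This number is at least $e$, with equality only for the standard representations of $\fsl$ and $\fsp$, their duals, and $\fso(6,2)$ of type (A).

If $\omega$ is not a highest weight vector $v\otimes u$, then $G_1[\omega]$ has larger dimension than the smallest of these closed orbits. This applies to $\fso(6,2)$ of type (A), where two representations occur.
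\end{proof}

\subsection{A Chern class}
We need the construction below in two variants. In the \emph{plain} variant we let $\beta$ be a constant map and put $d=0$. The \emph{twisted} variant applies when $M=N\otimes U$ and $\omega=v\otimes u$. Then $U$ is unitary, $\beta=[u]$ is a multivalued map to $\proj U$, and $d$ is the dimension of the Zariski closure $B$ of its image. After blowing up, $\CC u$ is a line subbundle of $U$ on $\oZ$. In both variants $\mu$ denotes the pull-back by $\beta$ of the Fubini--Study form.

For $x\in\bE_z$, let $\theta(x):T_zZ\to\bN_z/\bE_z$ be the Higgs field applied to $x$. With its components in an orthonormal basis, put $\eta_x=\frac{i}{2\pi}\sum_j\theta_j(x)\wedge\overline{\theta_j(x)}$. This semi-positive form has kernel $\ker\theta(x)$. Let $\mathbb E$ denote the average over a standard Gaussian $x$. The curvature matrix of $(\bN/\bE)^*$ has entries $\mathbb E\,\theta_j(x)\wedge\overline{\theta_k(x)}$, so Wick's formula gives
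\[c_j\bigl((\bN/\bE)^*\bigr)=\mathbb E\,\eta_x^j/j!\,.\]
Let $\rho\le e+d$ be the generic rank of $(\theta(x),d\beta)$, and put
\[\Theta_0=\mathbb E\,(\eta_x+\mu)^\rho .\]
This is a polynomial in Chern forms. It is semi-positive, and it is non-zero on a tangent subspace exactly when $(\theta(x),d\beta)$ has rank $\rho$ there for general $x$.

\emph{From now on we assume $\dim Z>\rho$.} Fix an ample class $\cA$ and put $\Theta=\Theta_0\cdot\cA^{\dim Z-1-\rho}$. On a boundary divisor, $\bE$ is an extension of a flat bundle by the Hodge bundle of the weight one part of the limit. So (P3) shows that $\Theta$ is non-negative on every prime divisor, and positive on big classes. Let $\cD$ be the set of components $D$ of $\Delta$ with $\Theta\cdot D>0$. These are the components on which $(\theta(x),d\beta)$, computed for the weight one part of the limit, still has rank $\rho$.

\begin{lem}\label{dich}
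Either $\rho=e+d$, or $\rho$ is the generic rank of $(\varphi,\beta)$. The second alternative always holds in type (A).
\end{lem}

\begin{proof}
In type (A), $\theta(x)$ and $d\varphi$ have the same kernel. In general, take a very general $z\in Z$ and a general $x\in\bE_z$, extended as a flat section. Let $\cU$ be the germ at $z$ of the locus where $x\in\bE$ and $\beta=\beta(z)$. By the constant rank theorem it is smooth of codimension $\rho$, with tangent space $\ker(\theta(x),d\beta)$. If $\varphi$ is constant on $\cU$, the second alternative holds.

Otherwise let $Z'$ be the Zariski closure of $\cU$, and $G'$ its connected algebraic monodromy group. As $z$ is Hodge generic, $\Lie G'$ is an ideal of $\fg$ \cite{An}. It contains $\fg_1'$, because $\varphi$ is not constant on $Z'$. Put $c=\dim G'\beta(z)$.

The factor $\fg_1'$ acts transitively on the compact dual of $\DD$ and trivially on $B$. The other factors act trivially on the compact dual. So the two conditions defining $\cU$ have codimension at least $e+c$ in the fibres of the torsor over $Z'$. Theorem \ref{AS} gives $\dim Z'\ge\dim\cU+e+c$.

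On the other hand, $\beta$ maps $Z'$ into the closure of $G'\beta(z)$, and $\beta$ is a submersion onto $B$ at $z$. Hence $\dim Z'\le\dim Z-d+c$. It follows that $\rho\ge e+d$.
\end{proof}

\begin{lem}\label{mono}
Let $D\in\cD$.
\begin{enumerate}
\item The operator $T$ vanishes on $H_\bullet$, and $\beta$ has rank $d$ on $D$.
\item The monodromy algebra of $\bigoplus_aH^1(C_a)$ has a simple factor $\fh$ with the following properties. It acts on $H_\bullet$ through a subalgebra of $\fg_1$. The irreducible $\fg_1$-modules occurring in $M_\bullet$ remain irreducible and pairwise non-isomorphic under $\fh$. Its conjugate $\sigma(\fh)$ is non-compact, and $\varphi|_D$ is the period map of this factor.
\end{enumerate}
\end{lem}

\begin{proof}
The Higgs field extends to logarithmic vector fields, and its value on $t\partial_t$ along $D$ is a non-zero multiple of $T$. Suppose $T\neq0$ on $N'$. Then $Tx\ne0$ for general $x$, while $Tx$ has no component in the weight one part of the limit. So $(\theta(x),d\beta)$ has rank at least $\rho+1$ near $D$, which is impossible. Thus $T$ has no component in $\fg_1'$. Being rational, it has none in $\fg_1$. In particular $\varphi$ extends across $D$.

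Let $\fh'$ be the sum of the non-compact factors of the monodromy algebra of $\bigoplus H^1(C_a)$ which act non-trivially on $N'$. It projects trivially to the compact factors of $\fg$. By Theorem \ref{satake} it therefore acts on $\fg_1'H$ through $\fg_1'$. We now follow the two cases of Lemma \ref{dich}.

Suppose that $\rho$ is the rank of $(\varphi,\beta)$. By the constant rank theorem, near a general point of $D$ this map has the same image as its restriction to $D$. So $\beta|_D$ has rank $d$. Moreover $\varphi(D)$ is Zariski dense in the compact dual of $\DD$, since by monodromy invariance this holds for $\varphi(Z)$. As $\varphi(D)$ lies in an orbit of $\fh'$, the image of $\fh'$ contains $(\fg_1')^{-1,1}$. It also contains the complex conjugate, so it equals $\fg_1'$.

Suppose that $\rho=e+d$, in type (B). On $D$, the map $\beta$ has rank $d$ and $\theta(x)$ has rank $e$. So for general $x$ and any $X\in(\fg_1')^{-1,1}$ there is $X_0\in(\fh')^{-1,1}$ with $X_0x=Xx$. Let $\Pi$ be an orthogonal projector of $N'$, of type $(0,0)$, commuting with $\fh'$. For components $x_1\in E$ and $x_2\in E^\dagger$ of $x$, the number $\langle[\Pi,X]x_1,x_2\rangle$ depends only on $Xx$. Hence it vanishes, and $[\Pi,X]=0$. Taking adjoints, $\Pi$ commutes with $\fg_1'$ and is scalar. So $N'$ is irreducible under $\fh'$, and $\fh'$ is simple by Theorem \ref{satake}.

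In the mixed case, a non-zero $\fh'$-invariant bilinear form on $N'$ would pair $E$ with $(N')^{0,1}$. The same argument, applied to the two components of $x$ in $E$, shows that it would be annihilated by all of $\Hom(E,(N')^{0,1})$. This is impossible because $p,q\ge2$. So $N'$ and $N'^*$ are not isomorphic under $\fh'$.

In all cases we take $\fh=\sigma^{-1}(\fh')$.
\end{proof}

\subsection{A negativity lemma}
For $D\in\cD$, let $k(D)$ be the smallest level of a component $C_a$ such that $\fh$ acts non-trivially on $H^1(C_a)$. The \emph{head} of a point of $D$ consists of its top differentials up to a common scalar, together with the $(C_a,[\omega_a])$ for $0<\ell_a\le k(D)$. If $k(D)=0$, then $D$ is tight exactly when the head map is generically finite.

The maps $\varphi$ and $\beta$ are constant on the fibres of the head map. For $\varphi$ this holds because $\sigma(\fh)$ acts non-trivially on the cohomology of one of the components in the head. For $\beta$ it holds because the top differentials determine the absolute class of $\omega\in H_\bullet$.

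If the head map is not generically finite, a general complete intersection curve in the closure of a general fibre is called a \emph{test curve}.

\begin{lem}\label{neg}
Let $P=\sum p_DD$ be a divisor supported on $\Delta$. Assume that $P\cdot\Theta>0$, and that $P\cdot\Gamma\ge0$ for all test curves $\Gamma$. Then there is $D\in\cD$ with $p_D>0$ whose head map is generically finite.
\end{lem}

\begin{proof}
Let $\Gamma\subset D$ be a test curve. We first show that every component $D'$ of $\Delta$ meeting $\Gamma$ belongs to $\cD$. As $\varphi$ is constant on $\Gamma$, the local monodromies of $N'$ along $\Gamma$ are trivial. Their logarithms are positive combinations of the logarithms attached to the components of $\Delta$, which are semi-positive for the polarization. Hence these vanish on $N'$, and $\varphi$ extends holomorphically near $\Gamma$. Since $\Gamma$ lies in a general fibre, $(\varphi,\beta)$ has locally the same image on a component of $D\cap D'$ as on $D$. So $\Theta_0$ is non-zero on $D'$.

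By (P1) there is a non-zero section $s$ of $K_\pi(\sum x_i)^{j}\otimes\pi^*\cA^{-1}$ for some $j$. For each component $D$ of $\Delta$, let $\alpha_D\ge0$ be the minimum of the orders of $s$ along the top components. Put $\Xi=\sum\alpha_DD$. We claim that $\Xi\cdot\Gamma<0$.

Choose a top component over $D$ realizing $\alpha_D$, and a general point $y$ on it. The top differentials are constant along $\Gamma$, so they persist at its special points. After a finite cover of $\Gamma$, the point $y$ thus defines a section of $\cC$ over $\Gamma$. Along this section $K_\pi(\sum x_i)$ is trivial and a generator of $L$ does not vanish. So near this section, the part of $\cC$ lying over any $D'$ belongs to a top component. Therefore $s$ restricts to a non-zero section of $\cA^{-1}(-\Xi)$ over $\Gamma$. This proves the claim.

Since $P\cdot\Theta>0$, some $D\in\cD$ has $p_D>0$. Among these choose one minimizing $c=\alpha_D/p_D$. The divisor $\Xi-cP$ has non-negative coefficients on $\cD$, and coefficient zero on $D$. A test curve $\Gamma\subset D$ would satisfy $(\Xi-cP)\cdot\Gamma\ge0$. This contradicts $\Xi\cdot\Gamma<0\le P\cdot\Gamma$.
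\end{proof}

\section{Poles and relative divisors}\label{poles}

\begin{defi}
A divisor $D\in\cD$ is \emph{relative} if it is vertical and tight, $T\omega=0$, and $Y_D$ is not invariant under $\exp\fu$.
\end{defi}

If $D$ is relative, then $(\exp\fu)Y_D$ is dense in $Y$. In particular $Y_D$ dominates $Y^\pure$.

\subsection{Poles of vector fields}
By Lemma \ref{levi}(1), a holomorphic form of class $X\omega$ is a tangent vector to $\widehat Z$. The derivative of a period of $\omega$ along this vector is the corresponding period of that form. In this subsection we use the plain variant of $\Theta$.

\begin{prop}\label{fields}
Let $\cF\neq0$ be a coherent sheaf of rational vector fields on $\oZ$. Assume that, outside a subset of codimension two:
\begin{enumerate}
\item[(a)] $\cF$ is locally generated by holomorphic forms $X\omega$, with $X$ a regular section of $\fg_1$;
\item[(b)] $\det\cF+c\lambda$ is a quotient of a nef bundle for some integer $c$, which is $0$ in type (B).
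\end{enumerate}
Then there are a relative divisor $D$ and a local generator $\xi=X\omega$ such that, for every non-zero holomorphic function $h$ vanishing on $\widehat D$,
\begin{equation}\label{drop}
\ord_D(\xi h)<\ord_D(h).
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1}: \emph{choice of $D$.} Let $r$ be the rank of $\cF$. The Kodaira--Spencer map gives a non-zero rational map $\bigwedge^r\cQ\to(\det\cF)^{-1}$, regular on $Z$. Let $P$ be the divisor supported on $\Delta$ for which $\bigwedge^r\cQ\to(\det\cF)^{-1}(P)$ is regular and non-zero along every component of $\Delta$. By (P2), $P-\det\cF$ is big and has non-negative degree on test curves.

The class $\lambda$ has degree zero on test curves, and $\lambda\cdot\Theta=0$ in type (A) by Lemma \ref{dich}. So (b) shows that $P$ satisfies the hypotheses of Lemma \ref{neg}. We obtain $D\in\cD$ with generically finite head map, and a generator $\xi$ whose image in $\cQ^*$ has a pole along $D$. In particular the fibre over $D$ is singular. Let $\xi_0=t^\nu\xi$, with $\nu\ge1$, be the logarithmic vector field which is regular and non-zero along $\widehat D$. Put $\tau=\xi_0(\log t)$ and $k=k(D)$.

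\medskip\noindent\textbf{Step 2}: \emph{$D$ is tight, and \eqref{drop} holds.} The part of $H_1(C,\CC)$ on which $\fh$ acts non-trivially lies in the span of the cycles on components of level at least $k$. Since $\fh$ has no invariants in $M_\bullet$, every absolute period of $\omega_\bullet$ is a period of $\omega$ on such a combination of cycles. So it has order at least $k$. As $T$ vanishes on $H_\bullet$, the forms $t^{-k}\omega_\bullet$ and $t^{-k}\xi$ are regular sections of $\pi_*K_\pi$.

Hence $\xi_0$ maps every period of $\omega$ into $t^{k+1}\cO[\log t]$. By Lemma \ref{lead}, for $\ell_a\le k$ and every relative cycle $\gamma$ of $C_a$ we have on $\widehat D$
\begin{equation}\label{head}
\xi_0\int_\gamma\omega_a=-\ell_a\tau\int_\gamma\omega_a .
\end{equation}
So the restriction of $\xi_0$ to $\widehat D$ fixes the top differentials and the rest of the head. It must therefore vanish. Thus $\xi_0\equiv\tau\,t\partial_t$ modulo $t$ times logarithmic fields, with $\tau\neq0$ on $\widehat D$. This gives \eqref{drop}. Taking $\ell_a=k$ in \eqref{head} gives $k=0$, so $D$ is tight.

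\medskip\noindent\textbf{Step 3}: \emph{$T\omega=0$.} Otherwise $T\omega_\circ\neq0$, and some period of $\omega_\circ$ has the form $h_0+h_1\log t$, with $h_0,h_1$ holomorphic and $h_1\ne0$. The function $h_1$ is itself a period of $\omega_\circ$. All these periods are killed by $\xi$. By \eqref{drop}, $h_1$ does not vanish on $\widehat D$. But $0=\xi_0(h_0+h_1\log t)=\xi_0h_0+\tau h_1$, and $\xi_0h_0$ vanishes on $\widehat D$. This is a contradiction.

Since the fibre is singular, it now follows from \eqref{node} that $D$ is vertical. So Lemma \ref{tight} applies.

\medskip\noindent\textbf{Step 4}: \emph{$D$ is relative.} The span $V_Y$ of $Y$ is the direct sum of $M_\bullet$ and of its $\fg_1$-invariants. Let $\Lambda\ne0$ be the $\fh$-module of linear forms on $V_Y$ vanishing on $Y_D$. We claim that $\fh$ acts trivially on $\Lambda$.

If not, there is a non-zero $\fh$-map $\gamma$ from $V_Y$ to a non-trivial irreducible module, which vanishes on $Y_D$. It factors through $H$. Write $\gamma=\gamma_\circ+\gamma_\bullet$ according to the above decomposition. By Lemma \ref{mono}, $\gamma_\bullet$ is zero or is equivariant for an action of $\fg_1$ on the target. There are three cases.
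\begin{itemize}
\item If $\gamma_\bullet=0$, then $\xi$ kills $\gamma(\omega)$, contradicting \eqref{drop}.
\item If $\gamma_\bullet\neq0$ vanishes on $Y_D$, then $\xi\gamma_\bullet(\omega)=X\gamma_\bullet(\omega)$. A coordinate of $\gamma_\bullet(\omega)$ of least order contradicts \eqref{drop}.
\item Otherwise, let $y$ be a general point of a divisor above $Y_D$ in the normalization of $Y$. The elements of $\fg_1$ tangent to this divisor at $y$ form a subspace of codimension at most one. They annihilate $\gamma_\bullet(y)\neq0$. But in a non-trivial irreducible module, the stabilizer of a non-zero vector has codimension at least two.
\end{itemize}
This proves the claim.

Take $0\ne\gamma\in\Lambda$. It is $\fh$-invariant, so it vanishes on $M_\bullet$. By \eqref{drop}, $\gamma(\xi)\neq0$. Lemma \ref{levi}(1) then gives $n\in[\fg_1,\fu]$ with $\gamma\circ n\ne0$ on $V_Y$. This linear form factors through $M_\bullet$. By the claim it is not in $\Lambda$. So $Y_D$ is not invariant under $\exp\fu$.
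\end{proof}

\subsection{The structure of relative divisors}
Here either variant of $\Theta$ may be used.

\begin{prop}\label{relative}
Assume Theorem \ref{tech} in dimension less than $\dim Z$, and let $D$ be a relative divisor.
\begin{enumerate}
\item We have $M_\bullet=N\otimes U$ and $\omega_\bullet=v\otimes u$, and $\fg_1$ acts on $N$ as $\fsl(N)$ or $\fsp(N)$.
\item For every flat local section $\epsilon$ of $\End U$, the holomorphic form $\epsilon\omega:=v\otimes\epsilon u$ has order at least $\ell_a$ along each $C_a$.
\end{enumerate}
\end{prop}

\begin{proof}
As $M$ vanishes on the vanishing cycles, there are flat projections $p_a:M\to H^1(C_a)$. Together they are injective on $\fh M$. Since $Y_D$ dominates $Y^\pure$, we have $p_a=0$ for the lower components. For the top ones, $p_a(M)$ is the span of the absolute periods of $Z_a$.

(1) Consider the components for which $\fh$ acts non-trivially on $N_a=p_a(M)$. By Lemma \ref{tight} and the induction hypothesis, $\fh$ acts on $N_a$ as $\fsl$ or $\fsp$, and the periods of $Z_a$ fill an open subset of a vector space $Y_a=N_a\oplus R_a$. The map $\varphi|_D$ factors locally through $Z_a$, and it is not constant. Put $v_a=p_a(\omega)$. We claim that, for two such components, $N_a\simeq N_b$ and $v_a$ is proportional to $v_b$.

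Suppose not. In the monodromy algebra of $V_a\oplus V_b$ over $D$, consider the stabilizer $\mathfrak s$ of $\omega_b$. Its flows preserve the locus of the pairs $(\omega_a,\omega_b)$, which is algebraic in the periods. They fix $(C_b,\omega_b)$, hence $\varphi$. Thus $d\varphi$ vanishes on $\mathfrak s\omega_a+\CC\omega_a\subset Y_a$.

This subspace contains $R_a$. Indeed, the unipotent radical restricts on $N_a\oplus N_b$ to an $\fh$-submodule of $\Hom(N_a,R_a)\oplus\Hom(N_b,R_b)$, which surjects onto the first summand. If $N_a\not\simeq N_b$, this submodule contains the first summand. If $N_a\simeq N_b$, we use a linear form equal to $1$ on $v_a$ and to $0$ on $v_b$.

The subspace also contains the image of $v_a$ under the stabilizer of $v_b$ in $\fh$. A direct computation in $\fsl$ and $\fsp$ leaves two possibilities. Either the subspace is all of $Y_a$; or $\dim N_a\ge3$, the modules $N_a$ and $N_b$ are dual, and the subspace is the hyperplane $v_b^\perp\oplus R_a$. The first case makes $\varphi$ constant. In the second, $\varphi$ has rank one and $[v_b]$ is constant on its fibres, although $v_b$ fills an open subset of $N_b$. Both are absurd, which proves the claim.

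So the component of $\omega$ in $\fh M$ is a tensor $v\otimes u$ of rank one, everywhere on $Y^\pure$. The group $G_1$ moves $\omega_\bullet$ and fixes $\omega_\circ$, so this forces $\fh M=M_\bullet$. By Lemma \ref{mono}, $M_\bullet$ is isotypic under $\fg_1$. Finally $G_1$ is transitive on $N\setminus\{0\}$, because this already holds for $\fh$. Theorem \ref{satake} then gives (1).

(2) We first show that all lower components have the same level. A general orbit of $\exp\fu$ in $Y$ is an affine space, and it meets $Y_D$ in a hypersurface. Two non-zero periods vanishing on $Y_D$ are therefore proportional on this orbit. Their ratio is a $\fu$-invariant rational function on $Y$, so it has order zero along $D$. By Lemma \ref{lead}, all lower levels are equal to a single number $\ell$. By \eqref{node}, each node joins a top component to a lower one.

By (1), $p_a(\epsilon\omega)=c_a\,p_a(\omega)$ for a rational function $c_a$ on $Y^\pure$. We take $c_a=0$ when $p_a(M_\bullet)=0$, in particular for the lower components. All $c_a$ are regular at the general point of $D$. The form $\epsilon\omega-c_a\omega$ has identically zero periods on the closed cycles of $C_a$, including those around the nodes. Let $j_a$ be its order along $C_a$, and $j=\min j_a$. It suffices to show that $j\ge\ell$.

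Suppose $j<\ell$, and choose $a$ with $j_a=j$. If $C_a$ is a top component, then $\epsilon\omega-c_a\omega$ has order at least $j$ on the neighbouring components. So its leading term on $C_a$ has at most simple poles. If $C_a$ is a lower component and $C_b$ is a neighbour, then $\epsilon\omega-c_b\omega$ has order at least $j$ on both. On $C_a$ it has the same leading term as $\epsilon\omega$. So again this leading term has at most simple poles. In both cases we obtain a non-zero form on $C_a$ with at most simple poles and no periods. This is impossible.
\end{proof}

\subsection{Poles of one-forms}

\begin{lem}\label{forms}
Suppose that $\omega=v\otimes u$ lies in a local subsystem $N\otimes U'\subset H$, where $U'$ is unitary of rank at least two and $v\otimes U'\subset H^{1,0}$. Then, for either variant of $\Theta$, there is a vertical and tight $D\in\cD$ with $T\omega=0$ and the following property. For some component $C_a$ and some flat local section $\epsilon$ of $\End U'$, the form $\epsilon\omega$ has order less than $\ell_a$ along $C_a$.

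If Theorem \ref{tech} holds in dimension less than $\dim Z$, then $\fh$ acts on $N$ as $\fsl(N)$ or $\fsp(N)$.
\end{lem}

\begin{proof}
For general $\epsilon$ the function $\epsilon\omega/\omega$ is not constant on $C$. So it has a pole, of order $j\ge1$, at some $x_i$. Its leading coefficient defines a non-zero map $\End U'\to\psi_i^{-j}$ over $Z$. Let $P$ be the divisor supported on $\Delta$ for which $\End U'\to\psi_i^{-j}(P)$ is regular and non-zero along every component of $\Delta$. The unitary bundle $\End U'$ is nef. So $P-j\psi_i$ is pseudo-effective and non-negative on test curves. By (P1), Lemma \ref{neg} applies to $P$.

Let $D$ be the resulting divisor. Since $p_D>0$, some $\epsilon\omega/\omega$ has a pole along the component containing $x_i$. In particular $D$ is vertical. As $\omega\in H_\bullet$, we have $T\omega=0$. By Lemma \ref{mono}, the class of a top differential $\omega_b$ has the form $v\otimes u_b$, with $u_b\ne0$. Hence $k(D)=0$ and $D$ is tight. The last assertion is Theorem \ref{tech} for $Z_b$, which is bi-algebraic by Lemma \ref{tight}.
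\end{proof}

\section{Linearity: proof of Theorem \ref{main}}\label{proof}

Let $Z$ be a counterexample to Theorem \ref{tech} of minimal dimension, among all strata. By Lemma \ref{orbit}, $\dim Z>e$, so the plain variant of $\Theta$ is available.

\medskip\noindent\textbf{Step 1}: \emph{$\omega=v\otimes u\in N\otimes U$. Moreover $\fg_1$ acts on $N$ as $\fsl(N)$ or $\fsp(N)$, or else $\fg_1$ is the non-compact algebra $\fso^*(2n)$ of type (B). If $\fg_1$ is compact, then $\fu\omega\neq0$.}

We define a sheaf $\cF$ of vector fields satisfying (a) and (b) of Proposition \ref{fields}. When $\fg_1$ is non-compact, let $\fk=F^0\fg_1/F^1\fg_1$. It is a direct summand of $\End E\oplus\End E^\dagger$, and $\fk\omega$ consists of holomorphic forms.

\begin{itemize}
\item Suppose that $\fg_1$ is compact. Let $\cF$ be the image of the unitary bundle $\fg_1$ under $X\mapsto X\omega$. It is non-zero.
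\item Suppose that $\fg_1$ is non-compact of type (A). Let $\cF$ be the image of $\fk$. Condition (b) holds because $\fk\otimes\lambda$ is nef. If $\cF=0$, then $F^0\fg_1$ fixes $[\omega]$, so $\dim G_1[\omega]\le\dim\DD=e$. Step 1 then follows from Lemma \ref{orbit}.
\item Suppose that $\fg_1$ is non-compact of type (B). Let $\cS\subset E$ and $\cS'\subset E^\dagger$ be the smallest saturated subsheaves carrying the components of $\omega_\bullet$ in $N$ and in $N^*$. We take $\cS'=0$ outside the mixed case. Let $\cF_0$ be the image in $\End\cS\oplus\End\cS'$ of the stabilizer of $(\cS,\cS')$ in $\fk$. It is the whole sum, or the kernel of a trace form when $\cS=E$ and $\cS'=E^\dagger$. Let $\cF$ be the sheaf of vector fields $\cF_0\omega$. The kernel of $\cF_0\to\cF$ is zero or generated by the identity, so $\det\cF$ is trivial. If $\cF=0$, then $\omega_\circ=0$, $\cS'=0$ and $\cS$ has rank one. Step 1 follows again.
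\end{itemize}

We may thus assume $\cF\ne0$. Proposition \ref{fields} provides a relative divisor, so $\fu\omega\ne0$. By Proposition \ref{relative}(1), $\omega=\omega_\circ+v\otimes u$, and $\fg_1$ acts on $N$ as $\fsl(N)$ or $\fsp(N)$.

Suppose $\omega_\circ\ne0$. Then $\omega_\bullet$ is a non-zero vector field on $Z$. Outside codimension two it has the form $X\omega$, where $X$ is regular and acts as the identity on the line subbundle spanned by $v$. Apply Proposition \ref{fields} to $\cF=\cO\cdot\omega_\bullet$. We get a relative divisor on which $\xi=\omega_\bullet$ satisfies \eqref{drop}.

Let $C_a$ be a component of maximal level. All its nodes are poles of $\omega_a$, so its relative cycles stay away from the nodes. One of them gives a period $h$ of $\omega$ of order exactly $\ell_a>0$. By Proposition \ref{relative}(2) with $\epsilon=\mathrm{id}$, the corresponding period $\xi h$ of $\omega_\bullet$ has order at least $\ell_a$. This contradicts \eqref{drop}. So $\omega_\circ=0$.

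\medskip\noindent\textbf{Step 2}: \emph{the case $\fso^*(2n)$ does not occur.}

In this case $N$ is orthogonal. The polarization of $H$ is alternating, so $U'=\Hom_{\fg_1}(N,H)$ is symplectic and has rank at least two. By Lemma \ref{forms}, a subalgebra of $\fg_1$ acts on $N$ as $\fsl(N)$ or $\fsp(N)$. This is impossible, as $\fg_1$ preserves a non-degenerate quadratic form.

\medskip
It follows that $M=N\otimes U$, and that $\proj Y^\pure=\proj N\times B$ for a subvariety $B$ spanning $\proj U$. Since $Z$ is a counterexample, $d=\dim B\ge1$. So Lemma \ref{forms} applies with $U'=U$.

\medskip\noindent\textbf{Step 3}: \emph{$\fu\omega=0$.}

Otherwise Lemmas \ref{levi}(2) and \ref{orbit} give $\dim Z>\dim\proj N+d\ge e+d$. So the twisted variant of $\Theta$ is available. Let $D$ be given by Lemma \ref{forms} for this variant. The divisor $Y_D$ dominates $B$ by Lemma \ref{mono}(1). It is invariant under $\fh$, which acts transitively on $N\setminus\{0\}$ and trivially on $U$. So $Y_D$ dominates $Y^\pure$.

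By Lemma \ref{levi}(2), the general fibres of $Y\to Y^\pure$ are orbits of $\exp\fu$. As $Y_D\neq Y$, the divisor $D$ is relative. Proposition \ref{relative}(2) now contradicts the property of $D$ given by Lemma \ref{forms}.

\medskip\noindent\textbf{Step 4}: \emph{conclusion.}

By Steps 1 and 3, $\fg_1$ is non-compact. By Lemma \ref{levi}(2), the span of $Y$ is $M=N\otimes U\subset V$. Let $D$ be given by Lemma \ref{forms} for the plain variant, and let $C_a$ be a component of maximal level. The meromorphic family $Z_a$ is bi-algebraic by Lemma \ref{tight}. By \eqref{node}, $\omega_a$ has a pole of order $\kappa+1\ge2$ at some node $y$.

All nodes of $C_a$ are poles, so restriction to this component is a flat map $V\to V_a$. It sends $\omega$ to $t^{\ell_a}(\omega_a+O(t))$. The image of $M$ is $N\otimes U_a$ for a quotient $U_a$ of $U$, and the class of $\omega_a$ has the form $v\otimes u_a$. The graded pieces of $V_a$ other than $H^1(C_a)$ have finite monodromy. Hence $N\otimes U_a$ has no residues and embeds in $H^1(C_a)$. This embedding is $\fh$-equivariant and $\fh$ is non-compact, so it respects the Hodge types. Thus the absolute class of $\omega_a$ is that of a \emph{holomorphic} form $\vartheta$. All periods of $\omega_a$ are constant linear combinations of the absolute periods of $\vartheta$.

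Compactify $Z_a$ as in Section \ref{prelim}, so that $\vartheta$ spans a line subbundle $L_a$ of the Hodge bundle. We first shrink $Z_a$ so that the periods identify $\widehat Z_a$ locally with the smooth locus of their Zariski closure $Y_a$. Along a boundary divisor, if $\vartheta$ generates $L_a$, the periods of $\omega_a$ lie in $\cO[\log t]$. By Lemma \ref{lead}, $\omega_a$ then has non-negative order along every component of the fibre. So its leading coefficient at $y$ is a regular non-zero map $L_a\to\psi_y^{-\kappa}$. By (P1), $L_a^{-1}$ is big.

Some power $L_a^{-j}$ therefore has a non-zero section $s$ vanishing on the boundary. The Hodge norm on $L_a$ is bounded below by a smooth norm. So the function
\[\Phi=|s(\vartheta)|^2/\|\vartheta\|^{2j}\]
tends to zero at the boundary, and attains a positive maximum on $Z_a$. At this point choose $X\in\fh^{-1,1}$ with $X\vartheta\ne0$. Such an $X$ exists because $\vartheta$ is not $\fh$-invariant. The line $\exp(\zeta X)\omega_a=\omega_a+\zeta X\omega_a$ lies in $Y_a$, and lifts to a small disc in $\widehat Z_a$. On this disc $s(\vartheta)$ is holomorphic and non-zero. Computing with the flat Hermitian intersection form, we find
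\[\|\vartheta(\zeta)\|^2=\|\vartheta(0)\|^2-|\zeta|^2\,\|X\vartheta(0)\|^2 .\]
Hence $\log\Phi$ is strictly subharmonic on the disc, and it cannot have a maximum at $\zeta=0$. This contradiction proves Theorem \ref{tech}, and with it Theorem \ref{main}. \qed

\section{Small genus: proof of Theorem \ref{small}}\label{genus}

Let $Z$ be a bi-algebraic family of genus $g\le3$, whose marked points are the zeroes of $\omega$. By Theorem \ref{main} we may assume $\fg M=0$. After a finite cover, the theorem of the fixed part gives a smallest constant quotient $A$ of the Jacobian with $Y^\pure\subset H^0(A,\Omega^1)$. Let $f:C\to A$ be the resulting map, so that $\omega=f^*\vartheta$.

The map $(f(x_i)-f(x_1))_{i\geq2}$ sends $Z$ into a translate of a smallest abelian subvariety $A'\subset A^{n-1}$. The image of $\pi_1(Z)$ has finite index in $H_1(A',\ZZ)$. Choose a lift $c\in\Lie A^{n-1}$ of a point of this translate, and let $\vartheta$ act coordinatewise. Then $Y$ is the closure of
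\[\{(\vartheta,\vartheta(c)+r):\ \vartheta\in Y^\pure,\ r\in R_\vartheta\},\qquad R_\vartheta=\vartheta(\Lie A')\subset\CC^{n-1}.\]
So $Y$ is linear as soon as $Y^\pure$ is linear and $R_\vartheta$ does not depend on the general $\vartheta$. Moreover $\dim R_\vartheta$ is the dimension of the general fibre of $Z\to\proj Y^\pure$. If $\dim Y^\pure=1$ we are done. Assume $\dim Y^\pure\ge2$, so that $\dim A\ge2$.

Suppose that $\dim A=g$. Then $C$ is constant by Torelli's theorem, so $R_\vartheta=0$. The minimality of $A$ gives $A'=0$. Thus the classes $x_i-x_1$ are constant in the Jacobian. If $n\ge2$, this leaves finitely many possibilities for the zeroes. If $n=1$, the zero is a Weierstrass point. In both cases $Z$ is a point, a contradiction.

There remains the case $g=3$, $\dim A=2$ and $Y^\pure=H^0(A,\Omega^1)$. Up to translation, the maps $f$ depend on at most one parameter. Indeed, if $f$ is birational onto its image, its deformations inject generically into the sections of a subsheaf of $K_C$, and two of these sections come from translations. Otherwise $f$ factors through an \'etale double cover of a genus two curve, which is rigid in $A$. Hence $\dim R_\vartheta\le1$.

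Suppose that $R_\vartheta$ varies. The maps $\vartheta:\Lie A'\to\CC^{n-1}$ form a pencil of maps of rank at most one with varying image. So they have a common kernel of codimension one. This common kernel is zero, hence $\dim A'=1$. Also $\dim Z=2$, so for general $f$ the form $\vartheta$ can vary freely.

Fix $f$ and vary $\vartheta$. The velocity of each $f(x_i)$ lies in $\ker\vartheta$. The velocity of $f(x_i)-f(x_1)$ also lies in a fixed subspace of dimension at most one, namely a projection of $\Lie A'$. So it vanishes for general $\vartheta$. Since some zero moves, they all move, and each $f(x_i)-f(x_1)$ stabilizes the curve $f(C)$. This curve generates $A$, so its stabilizer is finite. The differences are therefore torsion at the general point of $Z$, hence constant. This gives $A'=0$, a contradiction. So $R_\vartheta$ is constant and $Y$ is linear. \qed

\end{document}
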